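# Borel Summability for Nonlinear Differential Systems off Characteristic Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the formal solution of a singularly perturbed nonlinear system is Borel summable away from a network swept out by trees of characteristics. Nikolaev's theorem on forward-invariant domains is the case of an empty network. For linear systems of any rank with simple branch points and generic poles, we prove that WKB solutions are Borel summable off a finite spectral network. For every meromorphic linear system with distinct eigenvalues, the Borel transforms continue to the complement of a locally finite family of radial cuts. A rational example shows that this last statement, and hence resurgence, fails for nonlinear systems.

**Keywords:** exact perturbation theory, Borel resummation, exact WKB analysis, spectral networks

**2020 MSC:** 34M60 (primary), 34M40, 34E20

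## 0. Introduction

Consider a singularly perturbed system
$$\hbar\,\partial_x f=F(x,\hbar,f).$$
Near a leading-order solution with invertible, holomorphically diagonalisable Jacobian, it reduces to the form $\hbar Vg=g+\hbar G(x,\hbar,g)$, where $V=\operatorname{diag}(V_1,\dots,V_N)$ consists of holomorphic vector fields. Nikolaev [N1] proved that the formal solution is Borel summable on any domain where $G$ has uniform factorial asymptotics and which is invariant under the forward flows of all the $V_i$. When these flows point in different directions, such a domain must omit a two-dimensional region behind each singularity. The Stokes phenomenon, however, is expected to occur along curves.

**Main results.** Theorem 2.3 replaces iterated flows by branching trees of trajectories. A tree obstructs summability only if *all* its branches end near a singularity or a resonance. The theorem contains the main theorem of [N1], and it also bounds the distance to the first Borel singularity from below. For constant eigenvalues in a half-plane and a convex singular set, it gives the optimal summability region (Corollary 2.6).

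The same method gives two results on linear systems of arbitrary rank.

- With no hypothesis on the turning points or poles, only finitely many rays in the Borel plane are obstructed within any given distance (Theorem 3.2).
- With simple branch points and generic poles, WKB solutions are Borel summable off the spectral network if the network is finite and no wall runs into a branch point. For all but countably many directions, with no finiteness assumption, the Borel transform continues along the whole ray at every point off the network (Theorem 3.3).

One might hope that the first of these holds for all algebraic nonlinear systems. Proposition 2.7 disproves this. For linear systems two questions remain open here: the exponential bound when the network is infinite, and continuation to the other sheets of the Borel plane.

**Context.** Stokes curves of higher-order equations were studied in [BNR, AKT1] and organised into spectral networks in [GMN]. Summability off the network is known in rank two (see [N2]) and is stated as a conjecture in higher rank in [KKRTT, K]. Kuwagaki [K] constructs the networks from Stokes trees for a dense set of directions, and our Lemma 3.1 is a variant of his compactness theorem. Nemes [Ne] proves summability for a class of higher-order equations outside a sector behind each singularity. Special equations are treated by integral transforms in [AKT2, KT]. The recent papers [AMNO, ALM] concern Painlevé systems, and an appendix of [AMNO] treats higher rank under further hypotheses.

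Solving a flatness equation with a homotopy operator, so that the solution concentrates on a scattering diagram, is an idea of Chan, Leung and Ma [CLM], following Kuranishi and Fukaya; see also [Fa]. We need a convergent version which is uniform on a whole Borel disc. The passage from bounded solutions to Borel sums is taken from [N1].

## 1. Perturbative Solutions

Write $\eta=1/\hbar$, $a=\operatorname{Re}\eta$ and $H_\kappa=\{a>\kappa\}$. In the $\hbar$-plane, $H_\kappa$ is a Borel disc. Let $\lambda_1,\dots,\lambda_N$ be nowhere vanishing holomorphic 1-forms on a Riemann surface $X$, with dual vector fields $V_i$, and put $\Lambda=\operatorname{diag}(\lambda_i)$. A *normalised system* is
$$dg=\eta\Lambda g+\Lambda G(x,\hbar,g).\tag{1.1}$$
As in [N1], we assume that $G$ is holomorphic on $X\times H_{\kappa_0}\times\{\max|y_j|<4\}$ and that, on this set,
$$\Big|G-\sum_{k<n}G_k(x,y)\hbar^k\Big|\le C^{n+1}n!\,|\hbar|^n\qquad(n\ge0).\tag{1.2}$$
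The radius 4 is arranged by rescaling $g$.

There is a unique formal solution $\hat g=\sum_{k\ge1}g_k\hbar^k$. Its Borel transform is $\sum_{k\ge0} g_{k+1}t^k/k!$. We call $\hat g$ *Borel summable* on an open set if, locally uniformly in $x$, the Borel transform continues to a tube around $\mathbb R_+$ with at most exponential growth. The direction $\theta$ is treated by replacing $\lambda_i$ with $e^{-i\theta}\lambda_i$ and $\eta$ with $e^{i\theta}\eta$.

Put $H^\pm_\kappa=\{\eta\in H_\kappa:\pm\arg\eta>-\pi/8\}$.

**Lemma 1.1 (approximate solutions).** *Let $\Delta\subset X$ be a disc. Let $g$ be a function on $\Delta\times H_\kappa$ which is $C^1$ in $x$ and holomorphic in $\eta$, with $|g|\le1$.*

*(a) If $g$ solves (1.1), then $\hat g$ is Borel summable on $\Delta$ with sum $g$. No other solution has $\hat g$ as its asymptotic expansion of factorial type.*

*(b) If $g$ solves (1.1) up to $O(e^{-Ta})$, then the Borel transform at each $x\in\Delta$ continues analytically along $[0,T)$.*

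*(c) The conclusion of (b) also holds if there are two such approximate solutions $g^\pm$ on $\Delta\times H_\kappa^\pm$, with $g^+-g^-=O(e^{-Ta})$ on the overlap.*

*Proof.* Part (a) is proved in Steps 2 and 3 of the main theorem of [N1], using the Nevanlinna–Sokal theorem [S]. Those steps use only that $g$ is a bounded holomorphic solution. We adapt Step 2 to prove (b) and (c), shrinking $\Delta$ and increasing $\kappa$ freely.

Replace $g$ by its Cauchy integral over a circle. Since $\bar\partial g=O(e^{-Ta})$, this changes $g$ by $O(e^{-Ta})$. The function $r=g-\hbar Vg+\hbar G(x,\hbar,g)$ is now holomorphic in $x$. Averaging it against a radial bump function and integrating by parts gives $r=O(e^{-Ta})$.

In case (c), do this for both $g^\pm$ and fix $T'<T$. The function $h=e^{T'\eta}(g^+-g^-)$ decays exponentially on the overlap. Its Cauchy integral along a real half-line writes $h=h^+-h^-$, with $h^\pm$ holomorphic and bounded on the upper and lower halves of a smaller half-plane. The functions $g^\pm-e^{-T'\eta}h^\pm$ then glue to a single $g$ with $r=O(e^{-T'a})$. So (c) reduces to (b).

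Fix $n$ and put $P_n=\sum_{k<n}G_k\hbar^k$. Choose discs $\Delta_0\supset\dots\supset\Delta_n$ with equally spaced radii between two fixed values. Define
$$u_0=0,\qquad u_{j+1}=\hbar Vu_j-\hbar P_n(x,\hbar,u_j).$$
By Cauchy's estimate, there is a small $c>0$, independent of $n$, such that $|u_j|\le1$ on $\Delta_j$ for $|\hbar|\le2c/n$. Since $u_n$ agrees with $\hat g$ through order $n$, we get $|g_n|\le(n/c)^n$ and
$$\Big|u_n-\sum_{k<n}g_k\hbar^k\Big|\le2(n|\hbar|/c)^n\qquad(|\hbar|\le c/n).$$
For $a>n/c$ we have
$$g-u_{j+1}=\hbar(V-J_j)(g-u_j)-\hbar(G-P_n)(x,\hbar,u_j)+r,$$
where $J_j$ is the mean of $\partial_yG$ between $u_j$ and $g$. The operator $\hbar(V-J_j)$ has norm at most $Cn|\hbar|\le\frac12$ from $\Delta_j$ to $\Delta_{j+1}$. Iterating, and collecting the terms that contain $r$, gives
$$g=\sum_{k<n}g_k\hbar^k+\hbar^np+e^{-T\eta}q\qquad(a>n/c),$$
with $p,q$ holomorphic, $|p|\le C^nn!$, and $q$ bounded.

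Let $b(t)$ be the inverse Laplace transform of $\hbar^2g$, computed on the line $a=2n/c$. The term containing $q$ contributes nothing for $t\le T$. Hence $b\in C^n[0,T)$ and $|b^{(n)}|\le C^nn!\,e^{2nT/c}$. Thus $b$ is real-analytic on $[0,T)$. Its Taylor series at $0$ is $\sum g_kt^{k+1}/(k+1)!$, so $b''$ continues the Borel transform. ∎

## 2. Characteristic Trees and Exact Solutions

### 2.1 Characteristic Trees

A *type* is a pair $\gamma=(i,\mathbf n)$ with $\mathbf n\in\mathbb N^N$. It stands for the monomial $y^{\mathbf n}$ in the $i$th equation, and is called *constant* if $\mathbf n=0$. Put
$$\lambda_\gamma=\lambda_i-\textstyle\sum_j n_j\lambda_j,\qquad\langle\gamma\rangle=1+|\mathbf n|.$$
If $\alpha=(i,\mathbf n)$, $\beta=(j,\mathbf n')$ and $n_j\ge1$, substitution produces the type $\alpha\circ\beta=(i,\mathbf n-e_j+\mathbf n')$. It satisfies $\lambda_{\alpha\circ\beta}=\lambda_\alpha+\lambda_\beta$. Fix a set of types which is closed under $\circ$ and contains those occurring in $G$. Only these types are used below.

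**Definition 2.1.** For each type $\gamma=(i,\mathbf n)$, let $\chi_\gamma:X\to[0,1]$ be smooth, with $\lambda_\gamma\ne0$ on its support. Let $v_\gamma$ be the real vector field with $\lambda_\gamma(v_\gamma)=\chi_\gamma$ and the same support, and let $\Phi_\gamma^u$ be its flow. These cutoffs are *admissible* if the following hold for one constant $C$.

1. Each flow exists for all $u\ge0$, and $\langle\gamma\rangle|v_\gamma|+|\nabla v_\gamma|+|d\chi_\gamma|\le C$ in the flat metric $|\lambda_i|$.
2. We have $|\lambda_i|\le C|\lambda_j|$ for all $i,j$ outside an open set $U$, possibly empty. The set $U$ is forward-invariant under all the flows, and on it $\chi_\gamma=1$ for constant types and $\chi_\gamma=0$ for the others.

Put $D_\gamma=\operatorname{supp}(1-\chi_\gamma)$.

For example, suppose the ratios $\lambda_i/\lambda_j$ are bounded. Take a cutoff $\chi$ with bounded gradient, supported at positive distance from the boundary of $X$ in the metric $|\lambda_1|$. Let $\sigma$ be a smooth step function equal to $0$ on $[0,\delta]$ and to $1$ beyond $2\delta$. By Cauchy's estimate, the functions $\chi_\gamma=\chi\cdot\sigma(|\lambda_\gamma/\lambda_1|/\langle\gamma\rangle)$ are admissible with $U=\varnothing$. Here $D_\gamma$ is a neighbourhood of the boundary and of the resonances $\lambda_\gamma=0$.

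**Definition 2.2.** A *$\gamma$-tree rooted at $x$* is a finite tree built recursively as follows. Its first edge is a forward segment of $v_\gamma$ from $x$, possibly of length zero. This edge ends either in $D_\gamma$, or at the common root of an $\alpha$-tree and a $\beta$-tree with $\alpha\circ\beta=\gamma$. The *mass* of a tree is the sum over its edges of $\int|\lambda_\gamma|$, each edge taken with its own type.

Let $m_\gamma(x)\in[0,\infty]$ be the infimum of the masses of $\gamma$-trees rooted at $x$. Let $m$ be the minimum of $m_\gamma$ over the constant types. The *characteristic network* is $W=\{m<\infty\}$.

By construction,
$$m_\gamma|_{D_\gamma}=0,\qquad m_{\alpha\circ\beta}\le m_\alpha+m_\beta,\qquad m_\gamma\le\int_0^u\chi_\gamma\circ\Phi_\gamma^s\,ds+m_\gamma\circ\Phi^u_\gamma.\tag{2.1}$$

### 2.2 Existence and Uniqueness of Exact Solutions

**Theorem 2.3 (summability off the network).** *Consider a normalised system satisfying (1.2), with admissible cutoffs. Then $\hat g$ is Borel summable on $X\setminus\overline W$. For some $\kappa$, its sum is a bounded holomorphic solution on $(X\setminus\overline W)\times H_\kappa$. It is the only solution having $\hat g$ as its locally uniform asymptotic expansion of factorial type.*

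*Moreover, if $m\ge T$ near a point $x\in X$, then the Borel transform at $x$ continues analytically along $[0,T)$.*

**Remark 2.4.** If $X$ is forward-invariant under all the $V_i$, take $U=X$. An edge of constant type cannot end in $D_\gamma=\varnothing$, and it always has a child of constant type. Hence $W=\varnothing$, and we recover the main theorem of [N1].

The theorem follows from a normal form in which each monomial is supported on its own trees.

**Proposition 2.5 (concentration on trees).** *For large $\kappa$ and $\eta\in H_\kappa$, there is a substitution $g=y+\psi(x,\eta,y)$ which transforms (1.1) into $dy=\eta\Lambda y+B(x,\eta,y)$. Here $\psi$ is $C^1$ in $x$, and holomorphic in $\eta$ and in $y$ on the unit polydisc. The Taylor coefficients in $y$ satisfy*
$$\sum_\gamma\langle\gamma\rangle\sup|\psi_\gamma|\le\kappa^{-1/2},\qquad|B_\gamma|\le Ce^{-(a-\kappa)m_\gamma}|\lambda_i|,$$
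*and $\psi_\gamma=0$ wherever $\chi_\gamma=0$.*

The 1-form $B$ is not holomorphic in $x$. This freedom is what allows us to localise it.

*Proof.* Constants $C$ are independent of $\kappa$ and $\eta$. Expand vector-valued forms as $\omega=\sum\omega_\gamma y^{\mathbf n}e_i$, and measure $\omega_\gamma$ in the metric $|\lambda_i|$. Put
$$\|\omega\|=\sum\sup|\omega_\gamma|,\qquad\|\omega\|_1=\sum\langle\gamma\rangle\sup|\omega_\gamma|.$$

**Step 1. The homotopy operator.** On the $\gamma$-component, define
$$d_\eta=d-\eta\lambda_\gamma\wedge,\qquad\iota=\iota_{v_\gamma},\qquad k=\kappa(1-\chi_\gamma).$$
By Cartan's formula, $L:=k-d_\eta\iota-\iota d_\eta$ equals $k+\eta\chi_\gamma-\mathcal L_{v_\gamma}$. It generates the semigroup
$$E_u\omega_\gamma=e^{-uL}\omega_\gamma=\exp\Big(-\int_0^u(k+\eta\chi_\gamma)\circ\Phi^s_\gamma\,ds\Big)(\Phi_\gamma^u)^*\omega_\gamma .$$
On functions and 1-forms, $\|E_u\|\le e^{(C-\kappa)u}$. Hence $K=\int_0^\infty E_u\,du$ inverts $L$ and has norm at most $C/\kappa$. The commutator $\Xi=d_\eta L-Ld_\eta$ is multiplication by $dk$, so $\|\Xi\|\le C\kappa$.

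Let $R$ be a bounded continuous 1-form. Suppose its distributional derivative $d_\eta R$ is continuous and $\iota d_\eta R$ is bounded. We claim that $\psi'=-K\iota R$ is $C^1$ and
$$d_\eta\psi'=R-K\big(kR+\Xi\psi'-\iota d_\eta R\big).\tag{2.2}$$
Indeed, $d_\eta E_u=E_ud_\eta-\int_0^uE_s\Xi E_{u-s}\,ds$. For smooth $R$ and $K_\tau=\int_0^\tau E_u\,du$, this gives
$$-d_\eta K_\tau\iota R=R-E_\tau R-K_\tau(kR-\iota d_\eta R)+\int_0^\tau\!\!\int_0^uE_s\Xi E_{u-s}\iota R\,ds\,du.$$
Only $R$ and $d_\eta R$ enter the right-hand side, so the identity extends to our $R$ by mollification. Letting $\tau\to\infty$ proves (2.2).

**Step 2. Fixing the gauge.** Put $A=\Lambda G$, and write $\psi_y$ for the Jacobian in $y$. The substitution $g=y+\psi$ gives
$$B=(1+\psi_y)^{-1}\big(A(y+\psi)-d_\eta\psi\big).$$
Put
$$R=B+d_\eta\psi=A(y+\psi)-\psi_yB.$$
The system (1.1) is Frobenius integrable, being a holomorphic ordinary differential equation. So is its transform, which means that
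$$d_\eta R=d_\eta B=-Q(B),\qquad Q(B)=\sum_jB_j\wedge\partial_{y_j}B.\tag{2.3}$$
For $\psi$ of class $C^1$, this holds distributionally by mollification.

We solve $\psi=-K\iota R$. We work among $C^1$ families $\psi$ which, over $U$, are holomorphic in $x$ and independent of $y$. For these, $\psi_y=0$ and $Q(B)=0$ on $U$. The map $\psi\mapsto\psi'=-K\iota R$ preserves this class, by the properties of $U$. Outside $U$ the metrics $|\lambda_i|$ are comparable, and therefore
$$\|\psi_yB\|\le C\|\psi\|_1\|B\|,\qquad\|\iota R\|_1\le C\|R\|,\qquad\|\iota Q(B)\|\le C\|B\|^2.$$
For the last bound, the factor $n_j$ produced by differentiating the $\alpha$-term is at most $\langle\alpha\circ\beta\rangle$, and it is absorbed by $v_{\alpha\circ\beta}$. Also, $A(y+\psi)$ is bounded and Lipschitz for $\|\psi\|_1\le1$, by Cauchy's estimates on the polydisc of radius 4.

Put $\epsilon=\kappa^{-1/2}$ and consider the set
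$$\|\psi\|_1\le\epsilon,\qquad\|d_\eta\psi\|\le b.$$
If $\kappa$ is large in terms of $b$, then $\|B\|\le C+2b$ and $\|R\|\le C$, with $C$ independent of $b$. By (2.2) and (2.3),
$$\|\psi'\|_1\le C/\kappa,\qquad\|d_\eta\psi'\|\le C+O_b(1/\kappa).$$
So we can fix $b$ such that the set is preserved for all large $\kappa$.

For two elements of the set, let $p$ and $q$ be the distances between them in the two displayed norms. The corresponding forms $B$ differ by $O(p+q)$, and the forms $R$ differ by $O(p+\epsilon q)$. The distances between the images therefore satisfy
$$p'\le C\epsilon^2(p+\epsilon q),\qquad q'\le C(p+\epsilon q).$$
Thus the map contracts $p+\epsilon q$. Its fixed point is holomorphic in $\eta$, being a uniform limit of holomorphic iterates. Where $\chi_\gamma=0$ the flow is stationary, so $\psi_\gamma=0$.

**Step 3. Concentration.** At the fixed point, (2.2) and (2.3) give
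$$B=K(kR+\psi\,dk)+K\iota Q(B).\tag{2.4}$$
Introduce the weights $w_\gamma=e^{-(a-\kappa)m_\gamma}$ and the norm $\|\omega\|_w=\sum\sup|\omega_\gamma|/w_\gamma$. Finiteness of this norm requires $\omega_\gamma=0$ where $m_\gamma=\infty$.

The third relation in (2.1) shows that $K$ still has norm at most $C/\kappa$. The second shows that $\|\iota Q(B)\|_w\le C\|B\|_w^2$, if we define $Q$ to be zero over $U$. The $\gamma$-component of $kR+\psi\,dk$ is supported in $D_\gamma$, where $w_\gamma=1$. So the first term of (2.4) has bounded weighted norm.

Now keep that first term fixed and iterate (2.4) from zero. For large $\kappa$, the iterates stay bounded in $\|\cdot\|_w$. They converge to $B$ in $\|\cdot\|$, by contraction. Hence $\|B\|_w\le C$. ∎

*Proof of Theorem 2.3.* Put $g=\psi(x,\eta,0)$. Then
$$dg-\eta\Lambda g-\Lambda G(x,\hbar,g)=-(1+\psi_y)B\big|_{y=0}.$$
The right-hand side vanishes off $W$, and it is locally $O(e^{-Ta})$ where $m\ge T$. Apply Lemma 1.1. ∎

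### 2.3 Convex Obstacles and Resonances

**Corollary 2.6.** *Let $D\subset\mathbb C$ be compact and convex. Let $\lambda_i=c_i\,dx$, where the convex hull of the constants $c_i$ omits $0$. Suppose (1.2) holds outside every neighbourhood of $D$. Then $\hat g$ is Borel summable outside the $N$ shadows $D-c_i^{-1}\mathbb R_+$.*

*Proof.* Let $D'$ be a small closed convex neighbourhood of $D$. Let $\chi$ vanish near $D$ and equal 1 outside $D'$. Write $\lambda_\gamma=c_\gamma dx$. Put $\chi_\gamma=\chi$ if $c_\gamma\neq0$, and $\chi_\gamma=0$ otherwise. The convex hull condition gives $|c_\gamma|\ge c\langle\gamma\rangle$ whenever $c_\gamma\ne0$, so these cutoffs are admissible.

Call $\gamma$ *blocked* at $x$ if $x\in D'$, or if $\bar c_\gamma$ lies in the convex cone $\mathbb R_+(D'-x)$. This property holds on $D_\gamma$, is closed under $\circ$, and propagates backwards along $v_\gamma$. It therefore holds at the root of every $\gamma$-tree. So $W$ lies in the shadows of $D'$, and we let $D'$ shrink to $D$. ∎

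The region is optimal. For $G_i=1/(x-p)$ with $p\in D$, the Borel transform is $-1/(x+t/c_i-p)$. When $D$ is a point, we exclude $N$ half-lines, whereas a common forward-invariant domain must omit the whole sector they span.

The next example shows the effect of trees ending at resonances.

**Proposition 2.7 (failure of resurgence).** *Consider*
$$\hbar\,\partial_xg_1=xg_1+\hbar,\qquad\hbar\,\partial_xg_2=g_2+\frac{\hbar}{1-g_1}.$$
*At $x=i$, the Borel transform of $\hat g_2$ cannot be continued along any of the segments $[0,t_n]$, where $t_n=\frac1{2n}-i$ and $n\ge1$. In particular, it is not endlessly continuable.*

*Proof.* Take $\theta\in(-\pi/2,0)$, different from all $\theta_n=\arg t_n$. Suppose $\operatorname{Re}(e^{i\theta}\eta)$ is large, and put $Z=e^{-i\theta/2}z$. The functions
$$g^\pm(z)=-\int_z^{\pm\infty e^{i\theta/2}}e^{-\eta(\zeta^2-z^2)/2}d\zeta$$
solve the first equation and satisfy $g^-=g^++\sqrt{2\pi\hbar}\,e^{\eta z^2/2}$. Integrating along $\zeta^2=z^2+2ue^{i\theta}$ shows that $g^\pm=O(\operatorname{Re}(e^{i\theta}\eta)^{-1/2})$ on $\pm\operatorname{Re}Z\ge0$.

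Points $x$ near $i$ lie in $\operatorname{Re}Z<0$. The ray $x+e^{i\theta}\mathbb R_+$ meets $\operatorname{Re}Z=0$ at a point $z_*$. For $n\ge0$, put $S_n=z-nz^2/2$. Let $\Gamma_n$ be the path from $z_*$ along which $e^{-i\theta}dS_n>0$. For $n\ge1$,
$$e^{-i\theta}\big(S_n-\tfrac1{2n}\big)=-\tfrac n2(Z-Z_n)^2,\qquad Z_n=e^{-i\theta/2}/n.$$
So $\Gamma_n$ is an arc of a hyperbola in $\operatorname{Re}Z\ge0$, asymptotic to one end of the vertical line through $Z_n$. The sign of $\operatorname{Im}e^{-i\theta}(\frac1{2n}-x)$ determines which end. Define
$$g_2=-\int_x^{z_*}\frac{e^{-\eta(z-x)}}{1-g^-}\,dz-\sum_{n\ge0}(2\pi\hbar)^{n/2}\int_{\Gamma_n}\frac{e^{-\eta(S_n-x)}}{(1-g^+)^{n+1}}\,dz.$$
On each path, $e^{-i\theta}(S_n-x)$ is positive and increasing, so the sum is bounded. On $\operatorname{Re}Z=0$, the series of integrands is the geometric expansion of the first integrand. By Cauchy's theorem we may therefore move $z_*$ to $0$. It follows that $(g^-,g_2)$ is a holomorphic solution near $x=i$, and Lemma 1.1(a) identifies it with the Borel sum.

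As $\theta$ crosses $\theta_n$, only $\Gamma_n$ changes its end. Take $\eta=se^{-i\theta_n}$ with $s\to\infty$. The sums on the two sides of $\theta_n$ differ by the $n$th term integrated over the whole vertical line through $Z_n$. By Laplace's method, this difference has modulus asymptotic to $C_ns^{-(n+1)/2}e^{-s|t_n|}$, with $C_n>0$.

If the Borel transform continued along $[0,t_n]$, the difference would be $O(e^{-s(|t_n|+\epsilon)})$ for some $\epsilon>0$. So infinitely many rays are obstructed within distance 2 of the origin, which endless continuability forbids. ∎

## 3. Linear Systems of Arbitrary Rank

Let $\overline X$ be a compact Riemann surface, and consider
$$df=(\eta\varphi+A)f.\tag{3.1}$$
Here $\varphi$ and $A$ are $N\times N$ matrices of meromorphic 1-forms, $A$ is polynomial in $\hbar$, and the discriminant of $\varphi$ is not identically zero. A point is *regular* if it is neither a pole nor a zero of the discriminant.

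Near a regular point, choose an eigenframe, so that $\varphi=\Lambda$. Write $\lambda_{ij}=\lambda_i-\lambda_j$. The $j$th WKB solution is $\hat s\exp\int(\eta\lambda_j+(A\hat s)_j)$. The vector $\hat s=e_j+O(\hbar)$ has $j$th entry 1 and solves
$$ds=\eta(\Lambda-\lambda_j)s+As-(As)_j\,s.\tag{3.2}$$
This is a normalised system for the other entries. We state our results for $\hat s$. Its summability implies that of the WKB solution normalised at a nearby point.

We will use the following observation.

**(∗)** Suppose a small gauge transformation $1+\psi$, with $\psi_{jj}=0$, makes the off-diagonal entries of (3.1) of size $O(e^{-Ta})$. Then $s=(1+\psi)e_j$ solves (3.2) up to $O(e^{-Ta})$.

Indeed, $ds=(\eta\Lambda+A-\sigma)s+O(e^{-Ta})$ for a scalar form $\sigma$, and the $j$th entry determines $\sigma$.

### 3.1 Continuation along Rays

A *web of phase $\theta$* is a finite rooted binary tree whose edges are labelled by pairs $ij$ with $i\ne j$. Along an edge $ij$, oriented away from the root, we require $e^{-i\theta}\lambda_{ij}>0$. An edge $il$ may split into edges $ij$ and $jl$. The mass is $\sum\int|\lambda_{ij}|$.

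In this subsection we pass to a finite branched cover on which the $\lambda_i$ are single-valued. Let $P$ be a finite set containing the zeros and poles of all $\lambda_{ij}$. Choose disjoint small coordinate discs $\{|z|<1\}$ about its points.

**Lemma 3.1.** *For each $M<\infty$ there is a finite set of phases $\Theta_M$ with the following property. If $\theta\notin\Theta_M$ and $\delta$ is small, then every web of phase $\theta$ and mass at most $M$, whose root and leaves lie in the discs $|z|\le\delta$, is contained in a single disc $|z|<1$.*

*Proof.* Consider a web with root and leaves in the discs $|z|\le\delta$ which is not contained in one unit disc. It has mass at least some $c>0$ outside the discs $|z|<\frac12$.

Call $ij$ *polar* in a disc if $\lambda_{ij}$ has a pole there, so that $|\lambda_{ij}|\ge c|dz/z|$. A polar edge which splits has a polar child. We can therefore follow polar edges until we reach a leaf or leave the disc, and $\log|z|$ changes by at most $M/c$ on the way. Put $\epsilon=\frac12e^{-M/c}$. Then no polar edge meets the annulus $\delta/\epsilon\le|z|\le\epsilon$.

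For the other labels, write $\lambda_{ij}=dS_{ij}$ with $S_{ij}(0)=0$. Then $|S_{ij}|\le C|z\lambda_{ij}/dz|$. By the coarea formula, we can choose two radii:

- $r_1\in[\epsilon/2,\epsilon]$, such that the web meets the circles $|z|=r_1$ in at most $C(M)$ points;
- $r_2\in[\delta/\epsilon,\epsilon/2]$, such that the sum of $|S_{ij}|$ over its intersections with the circles $|z|=r_2$ is $O(1/|\log\delta|)$.

Outside the discs of radius $r_1$, the web is a forest with boundedly many edges and bounded length. Join its ends radially to $P$, and let $I$ be the sum of the integrals of the $\lambda_{ij}$ over the resulting forest. The primitives $S_{ij}$ add at the vertices. Hence
$$I=e^{i\theta}m'+O(1/|\log\delta|),$$
where $m'\in[c,M]$ is the mass outside the discs of radius $r_2$.

The number $I$ is unchanged by small deformations of the forest which fix its ends. By the Arzelà–Ascoli theorem, it takes only finitely many values, independently of $\theta$ and $\delta$. If such webs exist for arbitrarily small $\delta$, then $\theta$ is the argument of one of the nonzero values. ∎

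**Theorem 3.2.** *For any system (3.1) and any regular point $x_0$, the Borel transform of $\hat s(x_0)$ extends holomorphically to the complement of a locally finite family of radial cuts. In particular, it continues along all but countably many rays.*

*Proof.* On the cover, choose a meromorphic eigenframe which is holomorphic and invertible at $x_0$. Add a scalar form to $\varphi$ so that no $\lambda_i$ vanishes at $x_0$; this does not affect $\hat s$. Enlarge $P$ to contain $x_0$, the zeros and poles of the $\lambda_i$, and the poles of $A$.

Fix $M$ and $\theta\notin\Theta_M$, and take $\delta$ from Lemma 3.1. Remove the closed discs of radius $\delta/3$ about the points of $P\setminus\{x_0\}$. What remains carries a linear normalised system, whose types are the pairs $ij=(i,e_j)$. Put $\chi_{ii}=0$. For $i\ne j$, let $\chi_{ij}$ vanish within radius $\delta/2$ of these points and equal 1 beyond radius $\delta$. These cutoffs are admissible by compactness.

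After deleting its subtrees of diagonal type, an $ij$-tree with $i\ne j$ is a web. Lemma 3.1 gives $m_{ij}\ge M$ near $x_0$. Proposition 2.5, (∗) and Lemma 1.1(b) now continue the Borel transform to distance $M$ in the direction $\theta$. ∎

### 3.2 Spectral Networks

Let $X$ be $\overline X$ with finitely many punctures, which include all the poles. We return to local labels for the sheets and take $\theta=0$. Assume the following.

**(S1)** The discriminant has only simple zeros in $X$, called *branch points*.

**(S2)** Near each puncture $z=0$ there is an eigenframe, meromorphic in a root of $z$ and permuted by the monodromy, in which
$$\lambda_{ij}\sim c_{ij}z^{-\nu-1}dz,\qquad A=O(|z|^{-\nu-1}).$$
Here $c_{ij}\ne0$ for $i\ne j$, and $\nu\ge0$ is independent of $i,j$. If $\nu=0$, we require $\operatorname{Re}c_{ij}\ne0$.

For instance, (S2) holds for a scalar equation in $\hbar\partial_x$ with coefficients in $\mathbb C[x]$ whose characteristic roots grow like a common power of $x$, with distinct leading coefficients.

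A *Stokes tree* is a web of positive mass each of whose leaves ends at a branch point where the two sheets labelling it collide. Apart from its leaves and root, it avoids the branch points. Let $m(x)$ now denote the infimum of the masses of Stokes trees rooted at $x$. The *spectral network* $W$ consists of the branch points and the points with $m(x)<\infty$.

For $0<M\le\infty$, we call the network *finite up to mass $M$* if the Stokes trees of mass at most $M$ satisfy two conditions:

- none is rooted at a branch point;
- those rooted in any compact set have bounded mass and a bounded number of leaves.

**Theorem 3.3 (summability off the spectral network).** *Assume (S1) and (S2).*

*(i) If the network is finite up to mass $\infty$, then $W$ is closed and $\hat s$ is Borel summable on $X\setminus W$.*

*(ii) If it is finite up to mass $M$, then the Borel transform at a regular point $x\in X$ continues along $[0,\min(M,m(x)))$.*

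*(iii) For all but countably many directions, the network is finite up to every finite mass. In these directions, the Borel transform continues along the whole ray at every $x\notin W$.*

Proposition 2.5 alone would let trees of every label end at every branch point. The main task is to carry the non-colliding labels through these points.

*Proof.* We first prove (i) and (ii) together, with $M=\infty$ in case (i).

**Step 1. Thickening the network.** Let $\Delta_\delta(p)$ be the closed coordinate disc of radius $\delta$ about a branch point $p$. Define a *$\delta$-tree* like a Stokes tree, but allow zero mass and allow each leaf to end anywhere in the corresponding disc. Let $m^\delta_{ij}$ be the infimum of the masses of $\delta$-trees with root label $ij$, capped at $M$.

Near a puncture write $\lambda_{ij}=q\,dz/z$. Moving towards the root at unit mass speed, $\log|z|$ has derivative $-\operatorname{Re}(1/q)$. If $\nu>0$, then $q$ has derivative $\nu+o(1)$. If $\nu=0$, then $\operatorname{Re}q$ has constant sign. So an edge entering a small punctured disc has $\operatorname{Re}q\ge0$ from then on, and this inequality is preserved at junctions. Hence a tree meeting such a disc has its root there. Let $X_0$ be the complement of these discs, chosen to contain any given point in its interior.

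Consider a sequence of $\delta$-trees with $\delta\to0$, roots in $X_0$, masses at most $M$, and boundedly many leaves. We claim that a subsequence either converges to a Stokes tree, with convergence of masses, or consists of single edges shrinking to a branch point.

We use induction on the number of leaves. A single edge which does not shrink converges to one of the three trajectories at a branch point. Continuous dependence applies because the limit meets no branch point within mass $M$. If $M=\infty$, the limit leaves any compact set within bounded mass, so the masses are bounded.

For several leaves, apply the claim to the two subtrees at the first junction. If one shrinks to $p$, then so does the other, since no Stokes tree of mass at most $M$ is rooted at $p$. Both are then labelled by the colliding pair, and two such edges cannot be joined. So both limits are Stokes trees, and the root edge converges as before. This proves the claim.

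Let $n_0$ bound the number of leaves of Stokes trees of mass at most $M$ rooted in $X_0$. A tree with more than $n_0$ leaves has a subtree with more than $n_0$ and at most $2n_0$ leaves. By the claim, for small $\delta$ the bound $n_0$ also holds for $\delta$-trees. Applying the claim once more, we obtain the following for small $\delta$.

**(a)** On $\Delta_\delta(p)$, we have $m^\delta_{ij}=0$ for the colliding pair and $m^\delta_{ij}=M$ for all other $i\neq j$.

**(b)** Given a regular $x$ and $T<\min(M,m(x))$, all $m_{ij}^\delta$ are at least $T$ near $x$. If $M=m(x)=\infty$, this holds with $T=\infty$.

In particular, $W$ is closed in case (i). Fix such a $\delta$, small enough that $x$ lies outside the discs.

**Step 2. Crossing the branch points.** Choose metrics on $X$ and on the bundle such that, near the punctures, the former is $|z^{-\nu-1}dz|$ and the frames of (S2) are orthonormal.

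Near $p$, label the colliding sheets $1,2$. The bundle splits holomorphically into a rank-two block and lines $l\ge3$. At $p$, the restriction of $\varphi$ to the block is a scalar plus a nilpotent. Before fixing $\delta$, choose the metric so that this splitting is orthogonal and the nilpotent is very small compared with all $\lambda_{1l}(p)$.

Outside the discs $\Delta_{\delta/2}(p)$, project the connection $d-A|_{\hbar=0}$ to the eigenlines. Near $p$, project it to the block and the lines. Interpolate inside $\Delta_{\delta/2}(p)$, subtract $\eta\varphi$, and call the result $\nabla_0$. Then (3.1) is $(\nabla_0-A')f=0$, with $A'$ bounded. The curvature $F$ of $\nabla_0$ is independent of $\eta$, supported in these discs, and acts only within the blocks. Let $d_\eta$ be the induced differential on endomorphism-valued forms.

For each sign $\pm$, define $\iota$ and $k$ on matrix entries as follows.

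- On diagonal entries, take $v=0$ and $k=\kappa$.
- On off-diagonal entries, take $\lambda_{ij}(v)=1$ and $k=0$, except in the next two cases.
- For the entries $12$ and $21$ in $\Delta_\delta(p)$, take $\lambda_{ij}(v)=\chi$ and $k=\kappa(1-\chi)$. Here $\chi$ vanishes on $\Delta_{2\delta/3}(p)$ and equals 1 near the boundary.
- For the entries $1l$ and $2l$, use on $\Delta_{2\delta/3}(p)$ the *same* constant vector $v$, chosen so that $\lambda_{1l}(p)(v)=e^{\mp i\pi/8}$. Interpolate convexly to the usual fields inside $\Delta_\delta(p)$. Treat $l1$ and $l2$ in the same way.

Both operators are smooth across $p$. Put $L=k-d_\eta\iota-\iota d_\eta$. It is a direct sum of transport operators in each of two overlapping regions: entry by entry outside the discs $\Delta_{\delta/2}$, and block by block inside the discs $\Delta_{2\delta/3}$. The speeds are bounded. So the local formulas agree and define $E_u=e^{-uL}$ for $u\le u_0$, and the semigroup law defines it for all $u$.

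For $\eta\in H^\pm_\kappa$ we have $\operatorname{Re}(\eta e^{\mp i\pi/8})\ge|\eta|/3$. On the entries joining the block to a line, $\eta\operatorname{ad}\varphi(v)$ therefore has Hermitian part at least $|\eta|/4$ in the inner disc. On every entry, in either region, the damping rate is at least $\kappa/4-C$. Thus $\|E_u\|\le Ce^{-\kappa u/4}$ for $u\le u_0$, with $C$ and $u_0$ independent of $\kappa$ and $\eta$. For large $\kappa$ it follows that $\|K\|\le C/\kappa$.

The same bound holds with the weights
$$w_{ij}=e^{-(a-\kappa)m_{ij}^\delta},\qquad w_{ii}=1.$$
Outside the discs this follows as in Proposition 2.5. Inside them, the weights are constant on each block by (a).

**Step 3. The gauge transformation.** For $\Psi=1+\psi$, put
$$B=\Psi^{-1}(A'\Psi-d_\eta\psi),\qquad R=A'\Psi-\psi B.$$
Flatness of $\nabla_0-B$ gives
$$d_\eta R=F+B\wedge B+[F,\psi].$$
Formula (2.2) holds with $\Xi=dk+[\iota_vF,\cdot\,]$, where $v$ is the field of the block being acted on. The added terms are bounded and Lipschitz. So the contraction in Proposition 2.5 applies in the supremum norms, and gives $\Psi^\pm$ on $H^\pm_\kappa$, with $\psi^\pm_{jj}=0$ outside the discs.

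At the fixed point the two commutators with $F$ cancel. Also $\iota F=0$, because $v=0$ on the colliding block over the support of $F$. Hence
$$B=K\big(kR+\psi\,dk-\iota(B\wedge B)\big).$$
The entries of $k$ are supported where $w=1$, and $w_{ij}w_{jl}\le w_{il}$. Step 3 of Proposition 2.5 therefore gives $|B^\pm_{ij}|\le Cw_{ij}$.

**Step 4. Matching the two signs.** On $H^+_\kappa\cap H^-_\kappa$, the matrix $\Pi=(\Psi^+)^{-1}\Psi^-$ satisfies $d_\eta\Pi=B^+\Pi-\Pi B^-$. Using the operators for the sign $+$, we get
$$\Pi=K(k\Pi)-K\iota(B^+\Pi-\Pi B^-).$$
The first term has bounded weighted norm. The second is a contraction in both the weighted and unweighted norms. Hence $|\Pi_{ij}|\le Cw_{ij}$.

By (b), the columns $s^\pm=\Psi^\pm e_j$ differ by $O(e^{-Ta})$ near $x$. By (∗), they solve (3.2) up to $O(e^{-Ta})$. Lemma 1.1(c) proves (ii). For $T=\infty$, the two columns glue to a bounded exact solution on $H_\kappa$, and Lemma 1.1(a) proves (i).

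**Step 5. Generic directions.** Exclude the phases in the sets $\Theta_M$ for $M\in\mathbb N$, and the finitely many phases which violate the residue condition in (S2). Fix $M$ and lift Stokes trees to the cover of Section 3.1.

By Lemma 3.1, a Stokes tree of mass at most $M$ rooted sufficiently near a branch point stays in the small disc about it. All its leaves then carry the colliding pair, so it is a single edge. Such an edge is not rooted at the branch point. It also follows that the junctions of all trees of mass at most $M$ stay a fixed distance from the branch points. In a tree with several leaves, each leaf edge therefore has mass bounded below. This bounds the number of leaves and proves (iii). ∎

## References

[AKT1] T. Aoki, T. Kawai, Y. Takei, *New turning points in the exact WKB analysis for higher-order ordinary differential equations*, in Analyse algébrique des perturbations singulières I, Hermann, 1994.

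[AKT2] T. Aoki, T. Kawai, Y. Takei, *On the exact steepest descent method: a new method for the description of Stokes curves*, J. Math. Phys. 42 (2001).

[ALM] M. Alameddine, S. Laub, O. Marchal, *Borel summation, exact WKB and the direct monodromy problem for the six Painlevé equations*, arXiv:2612.07304.

[AMNO] M. Alameddine, O. Marchal, N. Nikolaev, N. Orantin, *The WKB Riemann–Hilbert problem for the Painlevé I system*, arXiv:2610.20123.

[BNR] H. Berk, W. Nevins, K. Roberts, *New Stokes' line in WKB theory*, J. Math. Phys. 23 (1982).

[CLM] K. Chan, N. C. Leung, Z. N. Ma, *Scattering diagrams from asymptotic analysis on Maurer–Cartan equations*, arXiv:1807.08145.

[Fa] V. Fantini, *Deformations of holomorphic pairs and 2d-4d wall-crossing*, arXiv:1912.09956.

[GMN] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks*, Ann. Henri Poincaré 14 (2013).

[K] T. Kuwagaki, *On the generic existence of WKB spectral networks/Stokes graphs*, arXiv:2408.05399.

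[KKRTT] C. Kineider, G. Kydonakis, E. Rogozinnikov, V. Tatitscheff, A. Thomas, *Spectral Networks: Bridging higher-rank Teichmüller theory and BPS states*, arXiv:2412.03588.

[KT] T. Koike, Y. Takei, *Exact WKB analysis of second-order non-homogeneous linear ordinary differential equations*, RIMS Kôkyûroku Bessatsu B40 (2013).

[Ne] G. Nemes, *On the Borel summability of formal solutions of certain higher-order linear ordinary differential equations*, arXiv:2312.14449.

[N1] N. Nikolaev, *Borel summability for nonlinear differential systems on characteristic domains*, arXiv:2201.04526, version of November 2026.

[N2] N. Nikolaev, *Geometry and resurgence of WKB solutions of Schrödinger equations*, arXiv:2410.17224.

[S] A. Sokal, *An improvement of Watson's theorem on Borel summability*, J. Math. Phys. 21 (1980).
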